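\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Hb}{\overline H}
\newcommand{\DD}{\mathbb D^{1,2}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[KPZ equations without convexity]{Ergodicity and roughness of\\ Kardar--Parisi--Zhang equations without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Corrector, invariant measure, Kardar--Parisi--Zhang equation, non-convex Hamiltonian, one force--one solution, phase separation, roughness exponent, Stein identity, synchronization}
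\subjclass[2020]{60H15, 60H07, 60K35, 37L55, 35R60}

\begin{abstract}
We study the growth equation $\partial_th=\nu\Delta h+H(\nabla h)+\dot W$ on $\R^d$, where $\nu>0$, the Gaussian forcing is white in time and smooth with finite range in space, and $H$ is an arbitrary Lipschitz function. We prove that, in every dimension, a surface grown from a plane is never rougher than Brownian motion: its increments are sub-Gaussian with variance proxy $C|x-y|$, uniformly in time. Hence there is no phase separation, and every slope carries a space-time stationary solution. On the line we deduce the one force--one solution principle for every slope and classify the spatially homogeneous invariant measures. For unimodal noise covariance a matching lower bound shows that the roughness exponent is exactly $1/2$. No convexity, smallness or exact solvability is assumed. The proof combines a Gaussian integration by parts along spatial translations with an exchange symmetry of two polymers in one environment.
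\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kardar, Parisi and Zhang \cite{KPZ} proposed to describe the height $h=h(t,x)$ of a growing surface by an equation of the form
\begin{equation}\label{eq}
\partial_th=\nu\Delta h+H(\nabla h)+\dot W ,
\end{equation}
in which $H(p)$ is the speed at which a piece of surface of slope $p$ rises. They started from growth in the normal direction, $H(p)=\sqrt{1+|p|^2}$, and replaced $H$ by its quadratic Taylor polynomial. Behind this step is the belief that the form of $H$ does not matter on large scales.

On the line, the KPZ scaling theory \cite{KMH,Spo} makes this belief quantitative. It takes two facts for granted. First, each slope carries exactly one spatially ergodic stationary state. Second, in that state the height difference over a distance $L$ is of order $\sqrt L$. The theory then expresses the non-universal constants of the model through these states.

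For quadratic $H$ and space-time white noise both facts are theorems. Brownian motion with drift is invariant, and Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} showed that it is attractive and that there are no other spatially homogeneous ergodic states. That theory rests on the Hopf--Cole transformation and on the explicit invariant measures. For general $H$ neither is available, and without convexity the solution is not even the value of an optimization problem. This paper establishes both facts for every Lipschitz $H$, and proves existence and the upper bound on roughness in every dimension.

\subsection{Main contributions}
\begin{enumerate}[label={\rm(\roman*)}]
\item In every dimension, the solution started from a plane has sub-Gaussian increments on the scale $|x-y|^{1/2}$, uniformly in time and in the slope. The bound depends on $H$ only through its Lipschitz constant.
\item In every dimension, every slope carries a space-time stationary solution, which deviates from the plane by $O(|x|^{1/2+\varepsilon})$.
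\item On the line this solution is unique, is a function of the past of the noise, and attracts every spatially stationary initial condition with its slope. The spatially homogeneous ergodic states thus form exactly one family, indexed by all of $\R$. Where the effective Hamiltonian is curved, the solution attracts every Lipschitz initial condition with its slope.
\item On the line, for unimodal noise covariance, the Laplace transform of a stationary increment lies between those of two Brownian increments with explicit diffusivities.
\end{enumerate}
Our hypotheses exclude $\nu=0$ and superlinear $H$. In particular the results complement those for quadratic $H$ and do not contain them. We prove uniqueness only on the line, attraction in mean and not almost surely, and no central limit theorem.

\subsection{Stationary states and one force--one solution}
A one force--one solution (1F1S) principle says that the past of the noise determines a unique stationary solution of given slope. On the circle this goes back to \cite{Sin,EKMS}, and ergodicity is known there for non-convex fluxes as well \cite{DV}. On the line, 1F1S principles and stationary solutions were obtained for quadratic $H$ with several kinds of forcing \cite{BCK,Bak,BL,DGR,JRS,Li}. The white noise picture of \cite{JRS} was developed further in \cite{GRASS,DS}. Stationary solutions for quadratic $H$ in dimensions two and three were constructed in \cite{Dun}. Bakhtin and Khanin conjectured that the 1F1S principle holds for convex $H$ in every dimension, and that on the line the stationary solution has a Brownian scaling limit \cite[Conjectures 1 and 3]{BK}.

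The closest work without convexity is that of Drivas, Dunlap, Graham, La and Ryzhik \cite{DDGLR}. For superlinear, subquadratic $H$ and kick forcing on the line, they obtain a unique ergodic invariant measure for each slope in an unbounded set that is not explicit. The obstacle to reaching every slope is \emph{phase separation}. A surface of slope $\rho$ might break up into ever longer facets of slopes $\rho_1<\rho<\rho_2$, in which case no ergodic state of slope $\rho$ would exist. The same obstacle is familiar from attractive particle systems, whose hydrodynamics was developed around a closed set of densities that could not be identified \cite{Sep,BGRS}. When $H$ is convex one can hope to exclude facets through strict convexity of the effective Hamiltonian, as proved in the inviscid case in \cite{BD}. That route is closed for general $H$. We exclude facets by a direct bound on fluctuations.

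\subsection{Integration by parts and two polymers}
The derivative of $h(t,x)$ with respect to the noise is given by the law of a backward diffusion with drift $\nabla H(\nabla h)$. This is the generalized polymer of \cite{BK}, and its density solves the adjoint equation of \cite{Eva}. A spatial translation is an orthogonal transformation of the noise, so differentiating $h$ in space amounts to an infinitesimal rotation of a Gaussian vector. Integration by parts then gives
\[
\operatorname{Cov}\bigl(\nabla h(t,x),h(t,y)\bigr)=\E\,E\int_0^t\nabla R(X_r-X'_r)\,dr .
\]
Here $R$ is the spatial covariance of the noise, and $X,X'$ are independent polymers from $x$ and $y$ \emph{in the same environment}. The integrand vanishes while the polymers are far apart, and it changes sign when they are exchanged. Each time they come close, they become exchangeable with a probability bounded away from zero, and from then on they contribute nothing. So the right-hand side is bounded uniformly in $t$, whatever the drift is.

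The idea of obtaining a Stein identity for the gradient from Gaussian integration by parts and a pair of polymers is due to Gu and Quastel \cite{GQ}. They use it to prove the invariance of Brownian motion for the white noise KPZ equation. What we add is that such an identity follows from translation invariance alone, and that its kernel is bounded for every bounded drift in every dimension. Passing from a bounded Stein kernel to concentration is standard \cite{Cha,NV}. Our synchronization argument is a quantitative form of the coupling method of \cite{Lig}; compare \cite{DGR,DDGLR}.

\subsection{Notation and conventions}
$\E$ denotes expectation over the noise and any random initial data. $E$ denotes expectation over auxiliary diffusions, with the noise frozen. $P_t=e^{t\nu\Delta}$ is the heat semigroup. Constants $C$ may change from line to line. They may depend on the equation, the slope and the order of a moment, but not on time. The function $x\mapsto\rho\cdot x$ is denoted by $\rho\,\cdot$.

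\section{Solutions and polymers}\label{sec:set}

\subsection{The noise}
Fix $d\ge1$, $\nu>0$, $\ell>0$, and a function $H:\R^d\to\R$ with Lipschitz constant at most $\ell$. Let $\xi$ be white noise on $\R\times\R^d$ and let $\varphi\in C_c^\infty(\R^d)$ be nonzero. Put
\[
W(t,x)=\int_0^t\!\!\int\varphi(x-y)\,\xi(ds\,dy),\qquad R(x)=\int\varphi(x+y)\varphi(y)\,dy .
\]
The function $R$ is smooth and even. Fix $r_0$ such that $R(x)=0$ for $|x|\ge r_0$. We use a version of $W$ whose spatial derivatives of all orders are continuous and are $O(\log(2+|x|))$, locally uniformly in $t$. The corresponding weighted suprema have all moments.

\subsection{Solving the equation}
Let $\X$ be the separable Banach space of continuous $f:\R^d\to\R$ with $f(x)=o(|x|^2)$, normed by $\sup|f(x)|/(1+|x|^2)$. Let $\X_0=\{f\in\X:f(0)=0\}$. The solution $h(t,x)=h(t,x\,|\,s,f)$ started from $f\in\X$ at time $s$ is defined by
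\begin{equation}\label{mild}
h(t)=P_{t-s}f+\int_s^tP_{t-r}H(\nabla h(r))\,dr+\int_s^tP_{t-r}\,dW(r).
\end{equation}
The last integral is defined pathwise by integration by parts in $r$. Since $H$ is Lipschitz and $\nabla P_t$ has norm $O(t^{-1/2})$, Picard iteration in weighted supremum norms gives a unique solution for all $s$ and $f$ simultaneously. Its gradient is continuous for $t>s$. The solution maps form a flow that commutes with adding constants and with translations. An \emph{eternal solution} is a function with $h(t)=h(t,\cdot\,|\,s,h(s))$ for all $s<t$. For planar initial data we write
\[
h^\rho_s(t,x)=h(t,x\,|\,s,\rho\,\cdot).
\]

A random $f\in\X$ is a \emph{stationary initial condition} if the law of the pair $\bigl(f(z+\cdot)-f(z),\,\xi(\cdot,z+\cdot)\bigr)$ does not depend on $z$, and $\operatorname{osc}f=\sup_{|x|\le1}|f(x)-f(0)|$ is integrable. It has \emph{slope} $\rho$ if $f(x)=\rho\cdot x+o(|x|)$ almost surely. Differentiate \eqref{mild} and apply the singular Gronwall inequality to the Picard iterates. For stationary $f$ and $p\ge1$ this gives
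\begin{equation}\label{grad}
\E|\nabla h(s+1,0\,|\,s,f)|^p\le C\bigl(1+\E(\operatorname{osc}f)^p\bigr).
\end{equation}
In the same way, $\nabla h^\rho_0(t,0)$ has bounded moments for $t\le1$, and the supremum of $|h^\rho_0|$ over a bounded subset of $[0,\infty)\times\R^d$ has all moments.

A probability measure $\mu$ on $\X_0$ is \emph{invariant} if $h(t,\cdot\,|\,0,f)-h(t,0\,|\,0,f)$ has law $\mu$ whenever $f$ has law $\mu$ and is independent of $\xi$. It is \emph{homogeneous} if it is preserved by all the maps $f\mapsto f(z+\cdot)-f(z)$.

\subsection{Linear equations}
For a measurable drift $b$ with $|b|\le\ell$, let $Q^b_{t,x}$ be the law of the diffusion
\[
dX_r=b(t-r,X_r)\,dr+\sqrt{2\nu}\,dB_r,\qquad X_0=x .
\]
By Girsanov's theorem this law exists, is unique, and is strong Markov. We use three classical facts.

\begin{enumerate}[label={\rm(L\arabic*)}]
\item\label{L1} If $h$ and $\tilde h$ are solutions on $[s,t]$ with forcings $\dot W$ and $\dot W+g$, where $\int_s^t\sup_x|g|\,dr<\infty$, then
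\[
(\tilde h-h)(t,x)=E^{Q^b_{t,x}}\Bigl[(\tilde h-h)(s,X_{t-s})+\int_0^{t-s}g(t-r,X_r)\,dr\Bigr].
\]
Here $b$ is any drift with $|b|\le\ell$ and $H(\nabla\tilde h)-H(\nabla h)=b\cdot\nabla(\tilde h-h)$. This is the Feynman--Kac formula for the linear equation solved by $\tilde h-h$.

\item\label{L2} The diffusion has continuous positive transition densities. Over one unit of time, and between points at distance at most $A$, they are bounded below by a positive constant that depends only on $d,\nu,\ell,A$ \cite{Aro}.

\item\label{L3} Let $d=1$ and $g=0$, and let $(\tilde h-h)(s)$ be absolutely continuous. Then $v=\partial_x(\tilde h-h)$ solves $\partial_tv=\nu\partial_x^2v+\partial_x(bv)$. Therefore
\[
v(t,x)=\int q(y,x)\,v(s,y)\,dy,\qquad q>0,\qquad\int q(y,x)\,dx=1,
\]
where $q$ is the transition density from time $s$ to time $t$ of the forward diffusion with drift $-b$. It obeys the bound in \ref{L2}. It also satisfies $q(y,x)q(y',x')\ge q(y,x')q(y',x)$ for $y<y'$ and $x<x'$ \cite{KM}.
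\end{enumerate}

In \ref{L1} we have
\begin{equation}\label{speed}
|X_r-x|\le\ell r+\sqrt{2\nu}\,|B_r| .
\end{equation}
It follows that the solution map is continuous on $\X$ and conserves the slope. By \ref{L3}, on the line it preserves the order of gradients.

\section{Main results}

\subsection{Roughness and stationary states in every dimension}

\begin{theorem}\label{t:rough}
There is a constant $\sigma<\infty$, depending only on $d,\nu,\ell$ and $\varphi$, with the following property. For all $\rho\in\R^d$ and $t\ge0$, the function $f=h^\rho_0(t,\cdot)$ satisfies
\begin{equation}\label{subg}
\E\,e^{\lambda(f(y)-f(x)-\rho\cdot(y-x))}\le e^{\sigma^2\lambda^2|y-x|/2}\qquad\text{for all }x,y\in\R^d,\ \lambda\in\R .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:exist}
For every $\rho\in\R^d$ there is a homogeneous invariant measure $\mu_\rho$ that satisfies \eqref{subg}. For every such measure the following hold.
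\begin{enumerate}[label={\rm(\alph*)}]
\item For each $\varepsilon>0$, $\mu_\rho$-almost every $f$ satisfies $f(x)=\rho\cdot x+O(|x|^{1/2+\varepsilon})$ as $|x|\to\infty$.
\item The number $\Hb(\rho)=\int H(\nabla f(0))\,\mu_\rho(df)$ depends only on $\rho$ and is Lipschitz in $\rho$. On one event of probability one, for every $\rho$,
\begin{equation}\label{shape}
h^\rho_0(t,x)=\rho\cdot x+t\Hb(\rho)+o(t+|x|)\qquad\text{as }t+|x|\to\infty .
\end{equation}
\end{enumerate}
\end{theorem}

Part (a) is the absence of phase separation: almost every ergodic component of $\mu_\rho$ has slope $\rho$. By Kolmogorov's extension theorem, $\mu_\rho$ yields an eternal solution with space-time stationary gradient on an extended probability space. In the language of homogenization, $\Hb$ is the effective Hamiltonian and this solution provides a corrector at every slope.

\subsection{Synchronization and ergodicity on the line}
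In the rest of this section $d=1$.

\begin{theorem}\label{t:1f1s}
For each $\rho\in\R$ there is an eternal solution, defined on the probability space of $\xi$, whose gradient $u^\rho$ has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item $u^\rho(t,\cdot)$ is a function of the noise before time $t$. The field $u^\rho$ is covariant under space-time translations of the noise, and hence is mixing under each nontrivial translation. If $\rho<\rho'$, then $u^\rho\le u^{\rho'}$ almost surely.
\item For $s<t$,
\[
\E\,|\partial_xh^\rho_s(t,0)-u^\rho(t,0)|\le C\bigl(\log(2+t-s)\bigr)^{-1/2}.
\]
\item For every stationary initial condition $f$ of slope $\rho$,
\begin{equation}\label{sync}
\lim_{t\to\infty}\E\,|\partial_xh(t,0\,|\,0,f)-u^\rho(t,0)|=0 .
\end{equation}
\item Let $h$ be an eternal solution, on any extension of the probability space, such that $(\partial_xh,\xi)$ is stationary in space and time. If $\operatorname{osc}h(0,\cdot)$ is integrable and $h(0,\cdot)$ has slope $\rho$, then $\partial_xh=u^\rho$ almost surely.
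\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:class}
The measure $\mu_\rho$ is unique and is the law of $x\mapsto\int_0^xu^\rho(0,y)\,dy$. The homogeneous invariant measures under which $\operatorname{osc}f$ is integrable are mixtures of the measures $\{\mu_\rho\}_{\rho\in\R}$.
\end{corollary}

Deterministic initial data need a further hypothesis. Suppose that $H(p)=p$, and that $f'$ equals $1$ on the intervals $[2^j,2^j+2^{2j/3}]$ and $0$ elsewhere. Then $f$ has slope $0$, but \eqref{sync} fails along $t=2^j$.

\begin{theorem}\label{t:basin}
Suppose that $\Hb$ is differentiable at $\rho$ and is not affine on any nondegenerate interval containing $\rho$. Then \eqref{sync} holds for every Lipschitz function $f$ with $f(x)/x\to\rho$ as $|x|\to\infty$.
\end{theorem}

The hypothesis holds when $\Hb''(\rho)$ exists and is nonzero, which is the nondegeneracy condition of the scaling theory. We do not verify it at any particular slope, and no other result of the paper uses it.

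\subsection{The roughness exponent on the line}
Define
\[
\sigma_\pm^2=\frac1\ell\int_0^\infty|R'(y)|\,\bigl|e^{\pm\ell y/\nu}-1\bigr|\,dy\in(0,\infty).
\]

\begin{theorem}\label{t:lower}
Suppose that $R$ is nonincreasing on $[0,\infty)$. Then for all $\rho,\lambda\in\R$ and $L>0$,
\[
e^{\sigma_-^2\lambda^2(L-r_0)/2}\le\int e^{\lambda(f(L)-\rho L)}\,\mu_\rho(df)\le e^{\sigma_+^2\lambda^2L/2}.
\]
In particular, the variance of $f(L)$ lies between $\sigma_-^2(L-r_0)$ and $\sigma_+^2L$.
\end{theorem}

The hypothesis holds if $\varphi$ is even and nonincreasing on $[0,\infty)$. As $\ell\to0$, both $\sigma_\pm^2$ tend to $(2\nu)^{-1}\int R$, the diffusivity of the stationary state of the linear equation.

\section{Open problems}

\begin{problem}
Is $\mu_\rho$ unique when $d\ge2$?
\end{problem}

\begin{problem}
Extend Theorem \ref{t:rough} to superlinear $H$ and to $\nu=0$. Our use of bounded drift and positive viscosity is essential in Lemma \ref{l:swap}.
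\end{problem}

\begin{problem}
Prove that on the line $\mu_\rho$ has a Brownian scaling limit. The main step would be to show that the kernel $K(z,z')$ of Section \ref{sec:ibp}, for distant points, is asymptotically independent of the rescaled surface.
\end{problem}

\begin{problem}
Can $\Hb$ be affine on an interval when $H$ is not affine?
\end{problem}

\section{Integration by parts along translations}\label{sec:ibp}

This section proves Theorem \ref{t:rough}. Fix $\rho$ and $t>0$, and put
\[
h=h^\rho_0,\qquad F_x=h(t,x)-\rho\cdot x .
\]
Until the last paragraph of the section, assume that $H\in C^1$. The \emph{polymer measure} from $x$ is $Q_x=Q^b_{t,x}$ with $b=\nabla H(\nabla h)$. We write $D$ for the Malliavin derivative with respect to $\xi$, $\DD$ for its domain in $L^2$, and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R\times\R^d)$. See \cite{Nua}.

\begin{lemma}\label{l:mall}
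$F_x$ belongs to $\DD$ and has Gaussian tails. Moreover,
\begin{equation}\label{DF}
DF_x(s,y)=\one_{(0,t)}(s)\,E^{Q_x}\varphi(X_{t-s}-y).
\end{equation}
\end{lemma}

\begin{proof}
Let $k\in L^2(\R\times\R^d)$. Replacing $\xi$ by $\xi+\varepsilon k$ adds $\varepsilon g$ to the forcing, where $g(s,x)=\int\varphi(x-y)k(s,y)\,dy$. Let $h_\varepsilon$ be the new solution. By \ref{L1},
\[
h_\varepsilon(t,x)-h(t,x)=\varepsilon E^{Q^{b_\varepsilon}_{t,x}}\int_0^tg(t-r,X_r)\,dr,
\qquad b_\varepsilon=\int_0^1\nabla H\bigl(\nabla h+\theta\nabla(h_\varepsilon-h)\bigr)\,d\theta .
\]
Since $\sup_x|g(s,x)|\le R(0)^{1/2}\|k(s,\cdot)\|_2$, we obtain
\begin{equation}\label{CM}
|h_\varepsilon(t,x)-h(t,x)|\le|\varepsilon|\sqrt{R(0)t}\,\|k\|_2 .
\end{equation}
A square integrable functional that is Lipschitz along the Cameron--Martin space belongs to $\DD$, has Gaussian tails, and has its directional derivative as Malliavin derivative \cite[Sections 4.5 and 5.11]{Bog}.

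It remains to compute this derivative. The function $\sup_x|\nabla g(s,x)|$ is integrable over $[0,t]$, so \eqref{mild} and Gronwall's inequality give $\sup|\nabla h_\varepsilon-\nabla h|=O(\varepsilon)$. Thus $b_\varepsilon\to b$ pointwise and boundedly. By Girsanov's theorem and Pinsker's inequality, $Q^{b_\varepsilon}_{t,x}\to Q_x$ in total variation. The derivative in the direction $k$ is therefore $E^{Q_x}\int_0^tg(t-r,X_r)\,dr$, which is \eqref{DF}.
\end{proof}

\begin{lemma}\label{l:ibp}
Let $G\in\DD$ and $e\in\R^d$. The function $a\mapsto\E[F_{x+ae}\,G]$ is continuously differentiable, with derivative
\[
\E\,\bigl\langle -e\cdot\nabla_yDF_{x+ae},\,DG\bigr\rangle .
\]
\end{lemma}

\begin{proof}
Let $U_ak(s,y)=k(s,y-ae)$. This is an orthogonal group on $L^2(\R\times\R^d)$ with generator $A=-e\cdot\nabla_y$. Write the chaos expansions with symmetric kernels as $F_x=\sum_nI_n(f_n)$ and $G=\sum_nI_n(g_n)$. Because the initial condition is planar, $F_{x+ae}$ is $F_x$ evaluated at the noise $\xi(\cdot,\cdot+ae)$. Hence $F_{x+ae}=\sum_nI_n(U_a^{\otimes n}f_n)$, and
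\[
\E[F_{x+ae}\,G]=\sum_{n\ge0}n!\,\langle U_a^{\otimes n}f_n,g_n\rangle .
\]
By \eqref{DF}, $DF_x$ lies in the domain of $A$, and $\|A\,DF_x\|_2$ is bounded. Let $A_1$ denote $A$ acting on the first of the $n$ variables. Then $f_n$ lies in the domain of $A_1$, and
\[
\sum_{n\ge1}n\,n!\,\|A_1f_n\|^2=\E\|A\,DF_x\|^2<\infty,\qquad\sum_{n\ge1}n\,n!\,\|g_n\|^2=\E\|DG\|^2<\infty .
\]
By the symmetry of the kernels, the $n$th term of the series for $\E[F_{x+ae}G]$ has the continuous derivative $n\,n!\,\langle A_1U_a^{\otimes n}f_n,g_n\rangle$. The Cauchy--Schwarz inequality shows that these derivatives are summable uniformly in $a$. Their sum is $\E\langle A\,DF_{x+ae},DG\rangle$.
\end{proof}

Define the vector-valued random kernel
\begin{equation}\label{K}
K(z,z')=E^{Q_z\otimes Q_{z'}}\int_0^t\nabla R(X_r-X'_r)\,dr .
\end{equation}
By \eqref{DF} and the definition of $R$, we have $\langle-e\cdot\nabla_yDF_z,DF_{z'}\rangle=e\cdot K(z,z')$.

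Let $M=F_y-F_x$. Since $M$ has Gaussian tails and a bounded derivative, $G=e^{\lambda M}$ lies in $\DD$, and $DG=\lambda e^{\lambda M}(DF_y-DF_x)$. Integrating Lemma \ref{l:ibp} along the segment from $x$ to $y$ gives the Stein identity
\begin{equation}\label{stein}
\E[Me^{\lambda M}]=\lambda\,\E[Te^{\lambda M}],\qquad
T=\int_0^1(y-x)\cdot\bigl(K(z_a,y)-K(z_a,x)\bigr)\,da,
\end{equation}
where $z_a=x+a(y-x)$. The next lemma is deterministic.

\begin{lemma}\label{l:swap}
There is $\kappa<\infty$, depending only on $d,\nu,\ell,\varphi$, such that $|K(z,z')|\le\kappa$ for all $t,z,z'$ and every drift $b$ with $|b|\le\ell$.
\end{lemma}

\begin{proof}
For $0\le r\le t$ let
\[
K_r(z,z')=E\Bigl[\int_r^t\nabla R(X_{r'}-X'_{r'})\,dr'\Bigm|X_r=z,\ X'_r=z'\Bigr],
\]
and let $m=\sup_{r,z,z'}|K_r(z,z')|$. Then $m\le t\|\nabla R\|_\infty<\infty$. The two diffusions have the same drift and $\nabla R$ is odd, so
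\begin{equation}\label{anti}
K_r(z',z)=-K_r(z,z').
\end{equation}
The integrand vanishes until the first time that $|X-X'|\le r_0$. By the strong Markov property, the supremum defining $m$ can be restricted to $|z-z'|\le r_0$.

Take such a pair. If $r>t-1$, then $|K_r(z,z')|\le\|\nabla R\|_\infty$. Otherwise,
\[
|K_r(z,z')|\le\|\nabla R\|_\infty+\bigl|E\bigl[K_{r+1}(X_{r+1},X'_{r+1})\bigm|X_r=z,\ X'_r=z'\bigr]\bigr| .
\]
Let $V$ be the unit ball centered at $z$. By \ref{L2}, the conditional law of $(X_{r+1},X'_{r+1})$ dominates $\varepsilon$ times the uniform distribution on $V\times V$, where $\varepsilon>0$ depends only on $d,\nu,\ell,r_0$. By \eqref{anti}, the integral of $K_{r+1}$ over $V\times V$ is zero. The last expectation therefore has norm at most $(1-\varepsilon)m$.

We conclude that $m\le\|\nabla R\|_\infty+(1-\varepsilon)m$, and we may take $\kappa=\|\nabla R\|_\infty/\varepsilon$.
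\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rough}]
Lemma \ref{l:swap} gives $|T|\le2\kappa|y-x|$. By \eqref{stein}, the function $\psi(\lambda)=\log\E e^{\lambda M}$ satisfies $|\psi'(\lambda)|\le2\kappa|y-x||\lambda|$. Since $\psi(0)=0$, this proves \eqref{subg} with $\sigma^2=2\kappa$.

For a general Lipschitz $H$, let $H_n$ be mollifications of $H$. They have Lipschitz constant at most $\ell$ and converge to $H$ uniformly. By \ref{L1}, the corresponding solutions at time $t$ are within $t\|H_n-H\|_\infty$ of $h$. So \eqref{subg} passes to the limit, as does \eqref{CM}.
\end{proof}

\section{Stationary states and the shape theorem}\label{sec:exist}

Let $f$ be a random continuous function with $f(0)=0$ that satisfies \eqref{subg}. Kolmogorov's continuity criterion bounds all moments of its $\frac13$-H\"older seminorm on each unit cube, uniformly over the cubes. Apply the same criterion to $N^{-1/2}(f(Nx)-\rho\cdot Nx)$ and sum over dyadic $N$. For each $\varepsilon>0$ this shows that
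\begin{equation}\label{Cf}
C_f=\sup_x\frac{|f(x)-\rho\cdot x|}{(1+|x|)^{1/2+\varepsilon}}
\end{equation}
has all moments. These bounds depend on the law of $f$ only through $\sigma$ and $\rho$.

In particular, the laws of $h^\rho_0(t,\cdot)-h^\rho_0(t,0)$, $t\ge0$, are tight in $\X_0$. Restarting the equation at time $t-1$ and using \eqref{grad}, we also get
\begin{equation}\label{gradunif}
\sup_{t\ge0}\E|\nabla h^\rho_0(t,0)|^p<\infty\qquad\text{for all }p\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:exist}]
The recentered solution is a Markov process on $\X_0$. It is Feller because the solution map is continuous. By tightness, the time averages of its laws from the initial condition $\rho\,\cdot$ have a weak limit point $\mu_\rho$. This measure is invariant by the Krylov--Bogoliubov theorem. It inherits homogeneity and \eqref{subg} from the approximating laws. Part (a) follows from \eqref{Cf}.

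For (b), let $f$ have law $\mu_\rho$ and be independent of $\xi$. By invariance and \eqref{grad}, $f$ is $C^1$ and $\nabla f(0)$ is integrable. Since $\E f(y)=\rho\cdot y$, taking expectations in \eqref{mild} gives $\E h(t,0\,|\,0,f)=t\Hb(\rho)$. By \ref{L1}, \eqref{speed} and \eqref{Cf} with $\varepsilon=1/4$,
\[
|h(t,0\,|\,0,f)-h^\rho_0(t,0)|\le C\,C_f\,(1+t)^{3/4}.
\]
Hence $\E h^\rho_0(t,0)=t\Hb(\rho)+O(t^{3/4})$ as $t\to\infty$, so $\Hb(\rho)$ depends only on $\rho$.

Fix $\rho$. By \eqref{CM} and Gaussian concentration, $h^\rho_0(n,z)$ is sub-Gaussian about its mean with variance proxy $R(0)n$. The Borel--Cantelli lemma gives \eqref{shape} along $(n,z)\in\N\times\Z^d$. The oscillation of $h^\rho_0(n,\cdot)$ on a unit cube has uniformly bounded moments of every order, so the lemma extends \eqref{shape} to $\N\times\R^d$. For $t\in[n,n+1]$, compare $h^\rho_0$ with $h^\rho_n$ using \ref{L1} and \eqref{speed}. The supremum of $|h^\rho_n(t,x)-\rho\cdot x|$ over $[n,n+1]\times(z+[0,1]^d)$ has all moments, and its law does not depend on $(n,z)$. One more application of Borel--Cantelli gives \eqref{shape} for this $\rho$.

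Finally, \ref{L1} and \eqref{speed} give
\[
|h^\rho_0-h^{\rho'}_0|(t,x)\le|\rho-\rho'|\,\bigl(|x|+\ell t+C\sqrt t\,\bigr).
\]
So $\Hb$ is Lipschitz, and \eqref{shape} extends from rational slopes to all slopes.
\end{proof}

\section{Synchronization and the one force--one solution principle}

From now on $d=1$.

\begin{lemma}\label{l:contract}
Let $h$ and $\tilde h$ be solutions on $[s,\infty)$ with absolutely continuous initial conditions, whose derivatives are integrable and jointly stationary with $\xi$ under spatial translations. Put $v=\partial_x(\tilde h-h)$ and $m(t)=\E|v(t,0)|$. Then $m$ is nonincreasing. If in addition
\begin{equation}\label{LLN}
\E\Bigl|\int_0^Av(t,x)\,dx\Bigr|\le B\sqrt A\qquad\text{for all }t\ge s\text{ and }A\in\N,
\end{equation}
then $m(t)\le C\,(B+m(s))\bigl(\log(2+t-s)\bigr)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $q$ be the kernel of \ref{L3} from time $t$ to time $t+A$, with $A\in\N$. Chaining \ref{L2} over $A$ unit steps gives a constant $c\in(0,1)$ such that $q(y,x)\ge c^A$ whenever $|x-y|\le A$. Let $I_j=[jA,(j+1)A)$ and write
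\[
q(y,x)=\frac{c^A}A\sum_{j\in\Z}\one_{I_j}(y)\one_{I_j}(x)+q'(y,x).
\]
Then $q'\ge0$ and $\int q'(y,x)\,dx=1-c^A$. Consequently
\[
\int_{I_0}|v(t+A,x)|\,dx\le c^A\Bigl|\int_{I_0}v(t,y)\,dy\Bigr|+\sum_j\int_{I_0}\int_{I_j}q'(y,x)|v(t,y)|\,dy\,dx .
\]
Take expectations and translate the $j$th term by $-jA$. In the resulting sum $y$ runs over $I_0$ and $x$ over all of $\R$, so the sum equals $(1-c^A)A\,m(t)$. The same computation with $q$ in place of $q'$, over an arbitrary time interval, shows that $m$ is nonincreasing.

Under \eqref{LLN} we have obtained $m(t+A)\le(1-c^A)m(t)+c^ABA^{-1/2}$. Iterating,
\[
m(t)\le BA^{-1/2}+m(s)\,(1-c^A)^{\lfloor(t-s)/A\rfloor}.
\]
For large $t-s$, choose the largest integer $A$ with $c^A\ge(t-s)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1f1s}]
\emph{Construction, and parts {\rm(a)} and {\rm(b)}.} Let $s'<s$, and apply Lemma \ref{l:contract} to $h^\rho_s$ and $h^\rho_{s'}$ on $[s,\infty)$. Theorem \ref{t:rough} gives \eqref{LLN} with $B=2\sigma$, and \eqref{gradunif} gives $m(s)\le C$. Thus, uniformly in $s'$,
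\[
\E|\partial_xh^\rho_s(t,0)-\partial_xh^\rho_{s'}(t,0)|\le C\bigl(\log(2+t-s)\bigr)^{-1/2}.
\]
So each increment $h^\rho_s(t,x)-h^\rho_s(t,0)$ converges in $L^1$ as $s\to-\infty$. Together with tightness, this shows that $h^\rho_s(t,\cdot)-h^\rho_s(t,0)$ converges in probability in $\X_0$ to a limit $f_t$. The limit is a function of the noise before time $t$, and it is covariant under translations.

The solution map is continuous, so for fixed $r<t$ we have $f_t=h(t,\cdot\,|\,r,f_r)-h(t,0\,|\,r,f_r)$ almost surely. Hence
\[
h(t,x\,|\,-n,f_{-n})-h(0,0\,|\,-n,f_{-n})
\]
does not depend on the integer $n>\max(-t,0)$ and defines an eternal solution. Its gradient $u^\rho$ is the $L^1$ limit of $\partial_xh^\rho_s$, which proves (b). A covariant function of white noise is mixing. Monotonicity in $\rho$ is inherited from the solutions $h^\rho_s$, which are ordered by \ref{L3}. This proves (a).

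\emph{Part {\rm(c)}.} Let $f_*=h(1,\cdot\,|\,0,f)$. It has slope $\rho$, and by \eqref{grad} its derivative is stationary and integrable. For $L>0$ put
\[
G(x)=f_*(x)-\frac1L\int_0^Lf_*(x+y)\,dy .
\]
This is a stationary field, and $f_*'(0)-G'(0)=L^{-1}(f_*(L)-f_*(0))$. By the ergodic theorem the right-hand side converges to $\rho$ in $L^1$ as $L\to\infty$. The truncation $G_N=(G\wedge N)\vee(-N)$ has derivative $G'\one_{\{|G|<N\}}$. Given $\varepsilon>0$, we can therefore choose first $L$ and then $N$ so that
\[
\E|f_*'(0)-\rho-G_N'(0)|\le\varepsilon .
\]
Let $\tilde h$ be the solution started at time $1$ from $\rho x+G_N(x)$. By the first claim of Lemma \ref{l:contract}, $\E|\partial_xh(t,0\,|\,0,f)-\partial_x\tilde h(t,0)|\le\varepsilon$ for all $t\ge1$. By \ref{L1}, $|\tilde h-h^\rho_1|\le N$ everywhere. The pair $\tilde h,h^\rho_1$ thus satisfies \eqref{LLN} with $B=2N$, and $\E|\partial_x\tilde h(t,0)-\partial_xh^\rho_1(t,0)|\to0$. By (b), the limit superior in \eqref{sync} is at most $\varepsilon$.

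\emph{Part {\rm(d)}.} By (c) with $f=h(0,\cdot)$, the quantity $\E|\partial_xh(t,0)-u^\rho(t,0)|$ tends to zero. By stationarity it does not depend on $t$, so it vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:class}]
Let $\mu$ be a homogeneous invariant measure with $\operatorname{osc}f$ integrable, and let $f$ have law $\mu$ and be independent of $\xi$. By the ergodic theorem $f$ has a random slope $\rho(f)$. This slope is unchanged by translations, so conditionally on it $f$ is still a stationary initial condition. By Theorem \ref{t:1f1s}(c), the finite-dimensional distributions of the recentered solution converge to those of $x\mapsto\int_0^xu^\rho(0,y)\,dy$, mixed over the law of $\rho(f)$. By invariance, $\mu$ equals this mixture. Applying this to any measure $\mu_\rho$ from Theorem \ref{t:exist} identifies it.
\end{proof}

\section{The lower bound on roughness}

\begin{proof}[Proof of Theorem \ref{t:lower}]
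Assume first that $H\in C^1$, and use the notation of Section \ref{sec:ibp}. Let $z<z'$, let $X,X'$ be independent polymers from $z,z'$, and put $Y=X'-X$. Let $\tau$ be the first zero of $Y$, with $\tau=\infty$ if there is none in $[0,t]$. By \eqref{anti}, $K_r$ vanishes on the diagonal. Since $R'(-y)=|R'(y)|$ for $y\ge0$, the strong Markov property gives
\[
K(z,z')=E\int_0^{\tau\wedge t}|R'(Y_r)|\,dr .
\]

\emph{Step 1: Bounds on the kernel.} The process $Y$ has quadratic variation $4\nu r$ and a drift $\beta$ with $|\beta|\le2\ell$. Define $g_\pm$ on $[0,\infty)$ by $g_\pm(0)=0$ and
\[
g_\pm'(x)=\frac1{2\nu}\int_x^\infty|R'(y)|\,e^{\pm\ell(y-x)/\nu}\,dy .
\]
These functions are nondecreasing and equal $\sigma_\pm^2/2$ on $[r_0,\infty)$. They satisfy $2\nu g_\pm''=-|R'|\mp2\ell g_\pm'$, and hence
\[
2\nu g_+''+\beta g_+'\le-|R'|\le2\nu g_-''+\beta g_-' .
\]
It\^o's formula up to time $\tau\wedge t$ yields
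\begin{equation}\label{Kbounds}
g_-(z'-z)-\tfrac12\sigma_-^2\,(Q_z\otimes Q_{z'})(\tau>t)\le K(z,z')\le\tfrac12\sigma_+^2 .
\end{equation}

\emph{Step 2: The polymers meet.} Repeat the upper bound of Step 1 with $|R'|$ replaced by a continuous, compactly supported function that dominates $\one_{[0,A]}$. This gives
\[
E\int_0^{\tau\wedge t}\one\{Y_r\le A\}\,dr\le C_A,
\]
where $C_A$ depends only on $A,\nu,\ell$. The drift is stationary in space, so the two polymers have the same averaged mean displacement, and $\E EY_r=z'-z$. After time $\tau$ they are exchangeable. Hence $\E E[Y_r;\tau>r]=z'-z$.

Let $\pi(r)=\E(Q_z\otimes Q_{z'})(\tau>r)$, which is nonincreasing in $r$. Splitting according to whether $Y_r\le A$ and using Markov's inequality, we get
\[
t\,\pi(t)\le\int_0^t\pi(r)\,dr\le C_A+t\,(z'-z)/A .
\]
So for $z'-z\le L$ we have $\pi(t)\le\delta_t:=\inf_{A>0}(C_A/t+L/A)$, and $\delta_t\to0$ as $t\to\infty$.

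\emph{Step 3: Conclusion.} Take $x=0$ and $y=L$ in \eqref{stein}, so that $T=\int_0^L(K(0,z)+K(z,L))\,dz$. Note that $2\int_0^Lg_-\ge\sigma_-^2(L-r_0)$. By \eqref{Kbounds} and Step 2,
\[
\sigma_-^2(L-r_0)-\sigma_-^2L\,\Theta\le T\le\sigma_+^2L,
\]
where $0\le\Theta\le1$ and $\E\Theta\le\delta_t$. The Cauchy--Schwarz inequality now gives, for $\lambda\ne0$,
\[
\sigma_-^2(L-r_0)\,\E e^{\lambda M}-\sigma_-^2L\bigl(\delta_t\,\E e^{2\lambda M}\bigr)^{1/2}\le\frac1\lambda\E[Me^{\lambda M}]\le\sigma_+^2L\,\E e^{\lambda M}.
\]
The constants depend on $H$ only through $\ell$, so by mollification these inequalities hold for all Lipschitz $H$. Let $t\to\infty$. By Theorem \ref{t:1f1s}(b), $M$ converges in law to $f(L)-\rho L$ under $\mu_\rho$, and \eqref{subg} provides uniform integrability. The logarithmic Laplace transform $\psi$ of the limit therefore satisfies $\sigma_-^2(L-r_0)\le\psi'(\lambda)/\lambda\le\sigma_+^2L$. Integrating in $\lambda$ completes the proof.
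\end{proof}

\section{Deterministic initial conditions}

We prove Theorem \ref{t:basin} by squeezing the gradient of the solution between those of planar solutions. The squeezing is done with solutions of Riemann problems.

Work on the event where \eqref{shape} holds for all slopes. Write $k^p=h^p_0$ and $h=h(\cdot,\cdot\,|\,0,f)$. By \ref{L1} and \eqref{speed}, $h-k^\rho=o(t+|x|)$. Call $c$ an \emph{upper slope} if, for every $A$ and all sufficiently large $t$,
\[
\partial_xh(t,x)\le\partial_xk^c(t,x)\qquad\text{for }|x|\le At .
\]
Define \emph{lower slopes} by the reverse inequality. Let $b_*$ be the infimum of the upper slopes and $a_*$ the supremum of the lower slopes. Both are finite by \ref{L3}, because $f$ is Lipschitz. By \eqref{shape}, $a_*\le\rho\le b_*$.

\begin{lemma}\label{l:squeeze}
Under the hypothesis of Theorem \ref{t:basin}, $a_*=b_*=\rho$.
\end{lemma}

\begin{proof}
Suppose that $a_*<b_*$. Then $\Hb$ is not affine on $[a_*,b_*]$. We may assume that it lies strictly below its chord at some point. Otherwise pass to $-h$, which replaces $H(p)$ by $-H(-p)$ and $\Hb(p)$ by $-\Hb(-p)$.

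\emph{Step 1: Choice of a velocity.} For all $w$ in some open interval, the minimum of $\Hb(p)+wp$ over $[a_*,b_*]$ is attained only at interior points. The minimizer is unique for all but countably many $w$. It can equal $\rho$ only if $w=-\Hb'(\rho)$. Fix $w$ for which there is a unique minimizer $p_0$, with $p_0\in(a_*,b_*)$ and $p_0\ne\rho$. Assume that $p_0>\rho$ and fix $c\in(p_0,b_*)$. We will show that $c$ is an upper slope, which is a contradiction. If $p_0<\rho$, the same argument produces a lower slope in $(a_*,p_0)$.

Choose $a<a_*$ and $b>b_*$ close to these numbers, and put
\[
\Gamma(y)=\min_{a\le p\le b}\bigl(py+\Hb(p)\bigr).
\]
If $a,b$ are close enough and $\eta>0$ is small, then for $|y-w|\le\eta$ all minimizers lie in $(\rho,c)$. On $[w-\eta,w+\eta]$, therefore, $\Gamma(y)-\rho y$ is strictly increasing and $\Gamma(y)-cy$ is strictly decreasing.

\emph{Step 2: The Riemann problem.} Suppose that $c$ is not an upper slope. Then there is a sequence of real times $n\to\infty$ and points $x_n=O(n)$ such that
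\begin{equation}\label{bad}
\partial_xh(2n,x_n)>\partial_xk^c(2n,x_n).
\end{equation}
Put $z=x_n-wn$. Let $g$ be the solution started at time $n$ from the function that vanishes at $z$ and has derivative
\[
\max(\partial_xh,\partial_xk^b)\ \text{ on }(-\infty,z),\qquad\min(\partial_xh,\partial_xk^a)\ \text{ on }(z,\infty).
\]
Let $G_n(s,y)=n^{-1}g(n+ns,z+ny)$. We claim that $G_n(1,\cdot)\to\Gamma$ locally uniformly.

For a large constant $\Lambda$, \ref{L3} gives $\partial_xk^{-\Lambda}\le\partial_xg\le\partial_xk^\Lambda$ at all times. By \eqref{shape}, the functions $G_n$ are therefore $\Lambda$-Lipschitz in $y$ up to a vanishing error, and they grow at most linearly, uniformly in $n$. Comparison with $k^0$ through \ref{L1} and \eqref{speed} shows that they are also Lipschitz in $s$ up to a vanishing error. So every subsequence has a further subsequence that converges locally uniformly to a Lipschitz function $G$. Since $a$ is a lower slope and $b$ is an upper slope, $G(0,y)=\min(ay,by)$.

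Now compare $g$ with $k^p$ through \ref{L1}, \eqref{speed} and \eqref{shape}. For all $p,y\in\R$, $s\ge0$ and $\varepsilon>0$ this gives
\[
\min_{|y'-y|\le\ell\varepsilon}\bigl(G(s,y')-py'\bigr)\le G(s+\varepsilon,y)-py-\varepsilon\Hb(p)\le\max_{|y'-y|\le\ell\varepsilon}\bigl(G(s,y')-py'\bigr).
\]
Suppose that a smooth $\phi$ touches $G$ from above at $(s,y)$ with $s>0$. Take $p=\partial_y\phi(s,y)$ and use the upper bound between times $s-\varepsilon$ and $s$. We get $\phi(s,y)\le\phi(s-\varepsilon,y)+\varepsilon\Hb(p)+O(\varepsilon^2)$, so $\partial_s\phi\le\Hb(\partial_y\phi)$ at $(s,y)$. The lower bound handles test functions touching from below. Thus $G$ is the Lipschitz viscosity solution of $\partial_sG=\Hb(\partial_yG)$. (This passage from affine to general data is standard; compare \cite{DK}.) Its initial condition is concave, so Hopf's formula \cite{BE} gives $G(1,\cdot)=\Gamma$. The claim follows.

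\emph{Step 3: Ordering.} At time $n$, both $\partial_x(g-h)$ and $\partial_x(g-k^c)$ are nonnegative to the left of $z$ and nonpositive to the right of $z$. Let $v$ be either of these functions and let $q$ be its kernel from time $n$ to time $2n$. By the determinant inequality in \ref{L3}, the ratio $q(y,x)/q(z,x)$ is nonincreasing in $x$ when $y<z$ and nondecreasing in $x$ when $y>z$. Hence $v(2n,x)/q(z,x)$ is nonincreasing in $x$. In particular, $v(2n,\cdot)$ cannot be negative at one point and positive further to the right.

By Steps 1 and 2 and \eqref{shape}, for large $n$,
\[
(g-h)(2n,x_n+\eta n)>(g-h)(2n,x_n),\qquad(g-k^c)(2n,x_n-\eta n)>(g-k^c)(2n,x_n).
\]
By the first inequality, $\partial_x(g-h)$ is positive somewhere to the right of $x_n$, so it is nonnegative at $x_n$. By the second, $\partial_x(g-k^c)$ is negative somewhere to the left of $x_n$, so it is nonpositive at $x_n$. Thus $\partial_xh\le\partial_xg\le\partial_xk^c$ at $(2n,x_n)$, which contradicts \eqref{bad}.
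\end{proof}

\begin{proof}[Proof of Theorem \ref{t:basin}]
Let $\delta>0$. By Lemma \ref{l:squeeze}, almost surely for all large $t$,
\[
|\partial_xh(t,0)-\partial_xk^\rho(t,0)|\le\partial_xk^{\rho+\delta}(t,0)-\partial_xk^{\rho-\delta}(t,0).
\]
The right-hand side is nonnegative and has mean $2\delta$. If $\Lambda$ exceeds the Lipschitz constant of $f$, the left-hand side is always at most $\partial_xk^\Lambda(t,0)-\partial_xk^{-\Lambda}(t,0)$, which is bounded in $L^2$ by \eqref{gradunif}. Hence
\[
\limsup_{t\to\infty}\E|\partial_xh(t,0)-\partial_xk^\rho(t,0)|\le2\delta .
\]
Let $\delta\to0$ and apply Theorem \ref{t:1f1s}(b).
\end{proof}

\end{document}
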